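\documentclass[letterpaper, DIV=15]{scrartcl}
\usepackage{amssymb,amsthm,mathtools,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Opt}{\operatorname{Opt}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A sharp complexity threshold for ground and Gibbs states of
transverse-field Ising models on all graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

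\begin{abstract}
We consider transverse-field Ising Hamiltonians on arbitrary graphs of maximal
degree $\Delta\ge3$, with couplings of either sign bounded by $J$, transverse
fields at least $b$, and arbitrary longitudinal fields. At every temperature,
including zero, their computational complexity changes exactly at the critical
coupling $J_c$ of the ferromagnet on the $\Delta$-regular tree. For $J\le J_c$,
classical randomized algorithms approximate the partition function and the
ground-state energy in polynomial time. Below the zero-temperature threshold the
Hamiltonians are also uniformly gapped. For $J>J_c$, even the free or ground-state
energy per spin is NP-hard to approximate. The algorithms rest on a covariance
bound that is uniform in time-dependent fields and on a Gaussian linearization of
the interaction. A covering inequality replaces the self-avoiding-walk tree of the
classical theory.

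\medskip\noindent
{\small\textbf{Keywords:} computational phase transition, Bethe lattice,
Ding--Song--Sun inequality, path-integral Monte Carlo, spectral gap}
\end{abstract}

\tableofcontents

\section{Introduction to transverse-field models of bounded degree}

Ising spins in a transverse field describe quantum magnets and quantum annealers.
They also provide some of the simplest non-commuting Hamiltonians whose energy is
hard to compute. On a graph $\cG=(V,E)$ with $N$ vertices, and in terms of the Pauli
matrices $S^x_u,S^z_u$, the Hamiltonian is
\begin{equation}\label{eq:H}
 H=-\sum_{uv\in E}J_{uv}S^z_uS^z_v-\sum_{u\in V}h_uS^z_u-\sum_{u\in V}b_uS^x_u .
\end{equation}
We fix $\Delta\ge3$ and $b>0$ and put $d=\Delta-1$. The class $\cH(J)$ consists of
all Hamiltonians \eqref{eq:H} with
\begin{enumerate}
\item an arbitrary graph $\cG$ of maximal degree at most $\Delta$,
\item couplings of either sign with $|J_{uv}|\le J$,
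\item transverse fields $b_u\ge b$ and arbitrary longitudinal fields $h_u\in\R$.
\end{enumerate}
The \emph{ferromagnet} on $\cG$ is the case $J_{uv}=J$, $b_u=b$, $h_u=0$. We write
$Z=\Tr e^{-\beta H}$ for the partition function and $\av{\cdot}_\beta$ for the Gibbs
state. The value $\beta=\infty$ refers to the ground state, which is unique by the
Perron--Frobenius theorem. Its energy is $E_0$.

For classical Ising models of bounded degree, approximating $Z$ becomes hard exactly
at the phase transition of the regular tree \cite{We06,SST14,SS14}. Harrow, Mehraban
and Soleimanifar \cite{HMS20} asked whether quantum systems show a similarly abrupt
change of complexity at a physical transition. We answer this question for $\cH(J)$
at all $\beta\in(0,\infty]$. The answers are Theorems~\ref{thm:gibbs}
and~\ref{thm:ground}.

Our starting point is an idea of Manai and Warzel \cite{MW26}. They transferred the
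correlation inequality of Ding, Song and Sun \cite{DSS23} to imaginary-time paths,
where it bounds the covariance of a quantum spin uniformly in time-dependent fields.
A Gaussian linearization of the interaction then gave them Hessian bounds and
logarithmic Sobolev inequalities at strong transverse field. We apply the covariance
bound to the whole interacting system, and we compare that system with the tree.

\subsection{The critical coupling of the Bethe lattice}

Fix two vertices $u,v$ at distance $r$ in the $\Delta$-regular tree. Let $g_r$ be the
supremum of $\av{S^z_uS^z_v}_\beta$ over the ferromagnets on all finite subtrees
containing them. Griffiths' inequalities give $g_{r+s}\ge g_rg_s$, so we may define
\begin{equation}\label{eq:Jc}
 \lambda(\beta,J)=\lim_{r\to\infty}g_r^{1/r}=\sup_{r\ge1} g_r^{1/r},\qquad
 J_c(\beta)=\sup\{J:\ d\,\lambda(\beta,J)\le1\}.
\end{equation}
As a function of $J$, $\lambda$ is nondecreasing and lower semicontinuous. Hence
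$d\lambda\le1$ also holds at $J=J_c$. Lemma~\ref{lem:steep} shows that
\begin{equation}\label{eq:mf}
 \frac{b}{\Delta\tanh(\beta b)}\le J_c(\beta)<\infty .
\end{equation}
The susceptibility of the tree is finite for $J<J_c$ and infinite for $J>J_c$, see
Subsection~\ref{sub:tree}. Two cases are familiar.
\begin{description}
\item[Classical Ising model] At $b=0$ one has $\lambda=\tanh(\beta J)$, and
\eqref{eq:Jc} is the usual uniqueness threshold.
\item[Quantum critical point] By scaling, $J_c(\infty)$ is a constant multiple of $b$.
For $\Delta=3$, cavity computations place the transition at $b/J\approx2.23$
\cite{KRSZ08}.
\end{description}

\subsection{Correlation inequalities}

Add a uniform longitudinal field $h$ to the ferromagnet on $\cG$ and let
\[
 \chi_\cG(\beta,J)=\max_{u\in V}\partial_h\av{S^z_u}_\beta\big|_{h=0}
\]
be its susceptibility. Throughout, $\alpha(\beta)=e^{-2\beta J_c(\beta)}$ for
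$\beta<\infty$, and $\alpha(\infty)=1/33$.

\begin{theorem}[Hessian bound up to the threshold]\label{thm:hessian}
Let $\cG$ have maximal degree at most $\Delta$. For $\beta\in(0,\infty]$ and
$J<J_c(\beta)$,
\begin{equation}\label{eq:chi}
 \chi_\cG(\beta,J)\le\frac{6}{\alpha(\beta)\,(J_c(\beta)-J)} .
\end{equation}
For all $\beta<\infty$ and all $J$, one has $\chi_\cG(\beta,J)\le\chi_\cG(\infty,J)$,
and every $H\in\cH(J)$ on $\cG$ satisfies $D^2_{\mathbf h}\log Z\le\beta\chi_\cG(\beta,J)$
as a quadratic form.
\end{theorem}
Subsection~\ref{sub:hessian} contains the proof.

\subsection{Functional integral and worldline dynamics}

Let $\beta<\infty$, $M\ge3$ and $\tau=\beta/M$. Trotter's formula approximates $Z$ by
a multiple $Z_M$ of the partition function of a classical Ising model on
$V\times\mathbb Z_M$. Its Gibbs measure is
\begin{equation}\label{eq:mu}
 \mu(\sigma)\propto\exp\sum_{i\in\mathbb Z_M}\Big(\tau\sum_{uv\in E}J_{uv}\sigma_{u,i}\sigma_{v,i}
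 +\tau\sum_uh_u\sigma_{u,i}+\tfrac12\sum_u\log\coth(\tau b_u)\,\sigma_{u,i}\sigma_{u,i+1}\Big).
\end{equation}
We call the first couplings \emph{spatial} and the last ones \emph{temporal}. The
vector $\sigma_u=(\sigma_{u,i})_i$ is the \emph{worldline} of $u$, and $\sigma_{\ne u}$
denotes all other worldlines. As $M\to\infty$, worldlines become paths
$\xi_u:\R/\beta\mathbb Z\to\{\pm1\}$. We write $\KL$ for the relative entropy.

\begin{theorem}[Entropy factorization]\label{thm:entropy}
Let $\beta<\infty$, $J<J_c(\beta)$ and $H\in\cH(J)$. If $M$ exceeds a polynomial in $N$
and $\beta$, then every probability measure $\nu$ satisfies
\begin{equation}\label{eq:AT}
 \KL(\nu\|\mu)\le A\sum_{u\in V}\E_\nu\KL\big(\nu(\cdot|\sigma_{\ne u})\,\big\|\,\mu(\cdot|\sigma_{\ne u})\big),
 \qquad A=3\,(1-J/J_c)^{-12\Delta/\alpha}.
\end{equation}
If $J<J_c(\infty)$, this holds at every finite $\beta$ with $J_c=J_c(\infty)$ and
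$\alpha=\alpha(\infty)$.
\end{theorem}
We prove this in Subsection~\ref{sub:entropy}. The \emph{worldline dynamics} picks a
uniformly random vertex and resamples its worldline from $\mu(\cdot|\sigma_{\ne u})$.
By convexity and the chain rule, \eqref{eq:AT} implies that each step multiplies the
relative entropy by at most $1-1/(AN)$. Total variation distance $\eps$ is therefore
reached after
\begin{equation}\label{eq:mix}
 O\Big(AN\log\frac{\log(1/\min\mu)}{\eps}\Big)
\end{equation}
steps.

\subsection{Long-range order}

Above the threshold, some finite graphs order while leaving room for further edges.

\begin{theorem}[Ordered graphs]\label{thm:LRO}
Let $\beta\in(0,\infty]$ and $J>J_c(\beta)$. There is $c>0$ with the following
property. For every even $k$ there are a graph of maximal degree at most $\Delta$ and a
set $U$ of $k$ vertices of degree at most one, such that the ferromagnet satisfies
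\[
 \Big\langle\Big(\frac1k\sum_{u\in U}S^z_u\Big)^2\Big\rangle_\beta\ge c .
\]
\end{theorem}
We call these graphs \emph{gadgets} and the vertices in $U$ \emph{terminals}. They are
constructed in Subsection~\ref{sub:LRO}.

\section{Applications to computational complexity}

In this section $\Delta$, $J$, $b$ and $\beta$ are fixed, with $b$ and finite $\beta$
rational. The input is a Hamiltonian $H\in\cH(J)$ with rational coefficients, and
$\Lambda$ is the sum of their absolute values. Randomized algorithms succeed with
probability at least $2/3$.

\subsection{Gibbs states}

In the classical case, algorithms below the tree threshold are based on Weitz's
self-avoiding-walk tree \cite{We06,SST14}. Hardness above it is due to Sly and Sun
\cite{SS14}, and the critical point itself was settled in \cite{CCYZ25}. Weitz's
construction needs spins with two values, so it does not apply to worldlines.

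For quantum models, complex zeros and cluster expansions give algorithms at high
temperature \cite{HMS20,MH21}. Crosson and Slezak \cite{CS25} proved rapid mixing of
the worldline dynamics for $\beta J\le1/(2\Delta+4)$. Bravyi \cite{Br15} treated
ferromagnets, and Martinelli and Wouts \cite{MWo12} the dynamics on trees. The closest
result is due to Vuong \cite{Vu26}. When degrees are unrestricted and the coupling
matrix is constrained by its spectral diameter, the computational threshold for this
diameter is the mean-field value $b/\tanh(\beta b)$, which also appears in \cite{MW26}.
In $\cH(J)$ the diameter can equal $2\Delta J$. By \eqref{eq:mf}, the spectral criterion
thus covers at most half of the interval $[0,J_c]$. The next theorem determines the
complexity for every $J$.

\begin{theorem}[Threshold at positive temperature]\label{thm:gibbs}
Let $0<\beta<\infty$.
\begin{enumerate}
\item If $J\le J_c(\beta)$, a classical randomized algorithm computes $\log Z$ up to an
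additive error $\eps$ in time polynomial in $N$, $\Lambda$ and $1/\eps$.
\item If $J>J_c(\beta)$, there is $c>0$ such that no randomized polynomial-time algorithm
computes $\log Z$ up to an additive error $cN$, unless $\mathrm{NP}=\mathrm{RP}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of part 1]
Let $\eps<1$ and $\eta=\eps/(2+2\beta\Delta JN)$. Multiplying all couplings by $1-\eta$
changes $\log Z$ by at most $\eps/4$. By \eqref{eq:trotter}, a polynomially large $M$
adds an error of at most $\eps/4$. Theorem~\ref{thm:entropy} now applies with
$A\le3\eta^{-12\Delta/\alpha}$, and it still applies if the couplings are scaled down
further. An update of a worldline samples a periodic Ising chain, which takes
polynomial time with transfer matrices. By \eqref{eq:mix}, all these measures can be
sampled approximately in polynomial time.

Switch on the couplings in $\lceil\beta\Delta JN\rceil$ equal steps. Without couplings,
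$Z_M$ is a product of traces of $2\times2$ matrices. The ratio of two successive
partition functions is the expectation, under the earlier measure, of a variable with
values in $[e^{-1},e]$. Polynomially many samples therefore determine the sum of the
logarithms of these ratios up to $\eps/2$.
\end{proof}
Part 2 is proved in Subsection~\ref{sub:hardT}.

\subsection{Ground states}

For small $J/b$, perturbation theory yields a uniform spectral gap for short-range
lattice models \cite{Ya06} and, on graphs of bounded degree, a polynomial-time
algorithm for $E_0$ \cite{BDL08}. Without a bound on $J/b$, computing $E_0$ to inverse
polynomial precision is StoqMA-complete, already for $\Delta=3$ \cite{BH17}. We show
that both tractability and the uniform gap end at the quantum critical point of the
Bethe lattice.

\begin{theorem}[Threshold at zero temperature]\label{thm:ground}
Let $J_c=J_c(\infty)$.
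\begin{enumerate}
\item If $J\le J_c$, a classical randomized algorithm computes $E_0$ up to an additive
error $\eps$ in time polynomial in $N$, $\Lambda$ and $1/\eps$.
\item If $J<J_c$, every $H\in\cH(J)$ has a spectral gap of at least
$\frac23\,b\,(1-J/J_c)^{396\Delta}$ above its ground state.
\item If $J>J_c$, there is $c>0$ such that computing $E_0$ up to an additive error $cN$
is NP-hard. Moreover, $\cH(J)$ contains Hamiltonians with arbitrarily small gap.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of parts 1 and 2]
We have $0\le E_0+\beta^{-1}\log Z\le\beta^{-1}N\log2$. Take $\beta=2N/\eps$ and run the
preceding algorithm. By the last assertion of Theorem~\ref{thm:entropy}, its running
time is also polynomial in $\beta$. This proves part 1.

Expanding \eqref{eq:AT} around $\nu=\mu$ gives
$\Var_\mu f\le A\sum_u\E_\mu\Var(f|\sigma_{\ne u})$. Let $f$ depend only on the spins
$s\in\{\pm1\}^V$ at time zero. The right side can only grow if we condition on
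$s_{\ne u}$ instead of $\sigma_{\ne u}$. As $M\to\infty$ and then $\beta\to\infty$, the law
of $s$ tends to $\psi^2$, where $\psi>0$ is the ground state. Let $s^u$ be $s$ with the spin
at $u$ flipped. Since $pq/(p+q)\le\frac12\sqrt{pq}$, summing over unordered pairs gives
\[
 \Var_{\psi^2}f\le\frac A2\sum_u\sum_{\{s,s^u\}}\psi(s)\psi(s^u)\big(f(s)-f(s^u)\big)^2
 \le\frac A{2b}\av{f\psi,(H-E_0)f\psi}.
\]
The gap is therefore at least $2b/A$.
\end{proof}
Part 3 is proved in Subsection~\ref{sub:hard0}.

The hard instances in both theorems have $h_u=0$, $b_u=b$, and two coupling values: a
ferromagnetic one and a weak antiferromagnetic one. We do not treat the uniform
antiferromagnet. We also leave open whether StoqMA-completeness sets in directly above
$J_c(\infty)$.

\section{Methods and proofs}

Theorem~\ref{thm:hessian} follows from three comparisons. The Ding--Song--Sun inequality
reduces signs and fields to the ferromagnet, a covering inequality reduces any graph to
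the tree, and Gaussian domination controls the tree. Gaussian linearization then gives
Theorem~\ref{thm:entropy}. The hardness proofs use Theorem~\ref{thm:LRO}.

We use the following facts about finite Ising models with couplings $K$ and fields $h$.
They are applied to \eqref{eq:mu}, and they pass to the limits $M\to\infty$ and
$\beta\to\infty$. A semicolon denotes a covariance, and $\sigma_B=\prod_{x\in B}\sigma_x$.
In the last three items $K\ge0$, $h=0$ and $G(x,y)=\av{\sigma_x\sigma_y}$.
\begin{description}
\item[Griffiths--Ginibre \cite{Gi70}] If $K,h\ge0$, then $\av{\sigma_B;\sigma_{B'}}\ge0$.
If $|K'|\le K$ and $|h'|\le h$, then $|\av{\sigma_B}_{K',h'}|\le\av{\sigma_B}_{K,h}$.
\item[Simon--Lieb {\cite[Lemma 2.7]{DT16}}] If $a\in S$, $a'\notin S$, and $G_S$ refers to
the model restricted to $S$, then
\begin{equation}\label{eq:SL}
 G(a,a')\le\sum_{y\in S,\,z\notin S}\tanh(K_{yz})\,G_S(a,y)\,G(z,a').
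\end{equation}
\item[Aizenman--Graham \cite{AG83}] With a sum over ordered pairs,
\begin{align}\label{eq:AG}
 \av{\sigma_a\sigma_{a'};\sigma_y\sigma_z}\ge{}&G(a,y)G(a',z)+G(a,z)G(a',y)\notag\\
 &-\sum_{x,x'}\tanh(K_{xx'})\av{\sigma_a\sigma_{a'};\sigma_x\sigma_{x'}}G(x',y)G(x',z)\notag\\
 &-G(a,a')\big[G(a,y)G(a,z)+G(a',y)G(a',z)\big].
\end{align}
\item[Random-cluster representation \cite{Gr06}] One has $G(x,y)=\Pp(x\leftrightarrow y)$,
where $\Pp$ is the random-cluster measure with cluster weight $2$ and
$p_e=1-e^{-2K_e}$. It satisfies the FKG inequality. Given the edges outside a set $F$, the
configuration on $F$ dominates the random-cluster measure of the subgraph $F$. It also lies
between the product measures with parameters $\tanh K_e$ and $p_e$.
\end{description}

\subsection{The Ding--Song--Sun inequality with signs}

For $K\ge0$ the next statement is \cite[Theorem 1.1 and Corollary 1.3]{DSS23}. We need
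couplings of either sign and therefore give a proof. It follows the induction in that paper.

\begin{proposition}\label{prop:DSS}
For real couplings $K$, real fields $g^\pm$, $h=|g^+-g^-|/2$, and every site $o$,
\begin{equation}\label{eq:DSS}
 \big|\av{\sigma_o}_{K,g^+}-\av{\sigma_o}_{K,g^-}\big|\le2\av{\sigma_o}_{|K|,h}.
\end{equation}
In particular, $|\av{\sigma_x;\sigma_y}_{K,g}|\le\av{\sigma_x\sigma_y}_{|K|,0}$ for every field $g$.
\end{proposition}

\begin{proof}
We induct on the number of sites and then on the size of the support of $h$. The case $h=0$
is trivial. Otherwise we may assume $g_v^+>g_v^-$ for some $v$. If the field at $v$ is reset
to $\gamma$, the magnetizations at $v$ of the systems $(K,g^\pm)$ and $(|K|,h)$ have the form
$\tanh(a_\pm+\gamma)$ and $\tanh(a+\gamma)$. Put $a'=(a_+-a_-)/2$. The induction hypothesis at
the site $v$, with both fields $g_v^\pm$ reset to $-(a_++a_-)/2$, gives $a'\le a$.

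Let $p$ be the probability of $\sigma_v=-1$ under $g^+$, and $q$ that of $\sigma_v=1$ under
$g^-$. The conditional laws given $\sigma_v$ do not depend on the fields at $v$. As these
fields vary, the difference in \eqref{eq:DSS} is thus an affine function $\Phi(p,q)$. Let
$m_0\le m_\infty$ be the values of $\av{\sigma_o}_{|K|,h}$ with $h_v$ reset to $0$ and to
$\infty$. We have two bounds on $\Phi$.
\begin{itemize}
\item If $p',q'\in(0,1)$ and $(1/p'-1)(1/q'-1)=e^{4a'}$, then $|\Phi(p',q')|\le2m_0$. Indeed, such
a point arises from equal fields at $v$, so the induction hypothesis applies.
\item $|\Phi(0,0)|\le2m_\infty$. This is trivial if $o=v$. Otherwise, freezing $\sigma_v=\pm1$
removes $v$ and leaves fields whose half-difference at $x$ is at most $h_x+|K_{xv}|$ in modulus.
The induction hypothesis and Griffiths' inequality apply.
\end{itemize}
For the actual fields, $X=1/p-1$ and $Y=1/q-1$ satisfy $XY=e^{4(a'+h_v)}$. By continuity there is
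$\theta\in(\max\{p,q\},1)$ such that $(p',q')=(p,q)/\theta$ is a point of the first kind. Since
$X+Y\ge2\sqrt{XY}$,
\[
 e^{4a'}=(\theta X+\theta-1)(\theta Y+\theta-1)\le\big(\theta\sqrt{XY}+\theta-1\big)^2 .
\]
Both factors in the middle are positive, and hence so is the last bracket. It follows that
\[
 \theta\ge\frac{1+e^{2a'}}{1+e^{2(a'+h_v)}}\ge\frac{1+e^{2a}}{1+e^{2(a+h_v)}}=:\theta_0 .
\]
As $\Phi$ is affine,
$|\Phi(p,q)|\le2\theta m_0+2(1-\theta)m_\infty\le2\theta_0m_0+2(1-\theta_0)m_\infty$. The right side
equals $2\av{\sigma_o}_{|K|,h}$, because in that system the field $h_v$ multiplies the probability of
$\sigma_v=-1$ by $\theta_0$. The covariance bound follows by letting $g^+-g^-$ be an infinitesimal
field at $y$.
\end{proof}

\subsection{A covering inequality}

A \emph{2-lift} of a graph has two copies of each vertex. Each edge is replaced either by the two
parallel or by the two crossed edges between the copies of its ends. Couplings and fields are copied.
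Lifts have been used to compare partition functions \cite{Ru12,Cs16}, and the classical magnetization
is known to be maximized by the tree \cite{CDKP22}. We need a comparison of magnetizations under a
single lift, since this can be applied in space-time. The proof uses duplicated variables as in
Lebowitz's work \cite{Le74}.

\begin{proposition}\label{prop:lift}
If $K,h\ge0$, the magnetization of a site is at most that of either of its copies in any 2-lift.
\end{proposition}

\begin{proof}
Let $\omega_e=-1$ on crossed edges and $\omega_e=1$ otherwise. Let $\cD$ be the set of sites whose two
copies carry different spins. Edges between $\cD$ and $\cD^c$ contribute no energy. Hence $\cD$ has weight
\[
 w_\omega(\cD)=Z_{\cD^c}(2K,2h)\,Z_{\cD}(2\omega K,0),
\]
where $Z_B$ is the partition function on $B$. The magnetization of either copy of $x$ is the average of
$f(\cD)=1_{x\notin\cD}\av{\sigma_x}_{\cD^c,2K,2h}$. This function is decreasing by Griffiths'
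inequality. The choice $\omega\equiv1$ gives two independent copies of the original model.

Adding a site $v$ to $B$ multiplies $Z_B(K,h)$ by $2\av{\cosh(h_v+\sum_{y\in B}K_{vy}\sigma_y)}_B$.
Expand the hyperbolic cosine and use the Griffiths--Ginibre inequalities. For $K,h\ge0$ the factor
increases with $B$, so $w_1$ is log-supermodular. Changing signs of couplings can only lower the factor,
so $w_\omega/w_1$ is decreasing. By the FKG inequality for $w_1$, the average of $f$ under $w_\omega$
is at least its average under $w_1$.
\end{proof}

\subsection{Gaussian domination on the tree}\label{sub:tree}

For the ferromagnet on the tree, let $G(u,s;v,t)$ be the supremum of $\av{\xi_u(s)\xi_v(t)}$ over finite
subtrees. For $u,v$ at distance $r$ put $\chi_r=\int G(u,0;v,t)\dd t$. The integral is over
$\R/\beta\mathbb Z$, or over $\R$ if $\beta=\infty$. A single spin has susceptibility $\tanh(\beta b)/b$,
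so Griffiths' inequalities give $\chi_r\ge g_r\tanh(\beta b)/b$. The susceptibility of the tree,
$\chi_{\rm tree}=\chi_0+\sum_{r\ge1}\Delta d^{r-1}\chi_r$, is therefore infinite if $d\lambda>1$.

\begin{lemma}\label{lem:tree}
If $\lambda<1$, then $\chi_r\le\lambda^r/(2J(1-\lambda))$. If $d\lambda<1$, then
$\chi_{\rm tree}\le3/(2J(1-d\lambda))$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the indicator of a bounded time interval, and set
$c_r=\iint\varphi(s)\varphi(t)G(u,s;v,t)\dd s\dd t$. The inequalities below are derived on finite trees at
finite $\beta$ and then passed to the limit.

Take a large ball centred at a vertex $w$. Given $\xi_w$, the branches are independent, and the conditional
mean $F_p$ of $\int\varphi\,\xi_u$ is the same for all $u$ at distance $p$ from $w$. Thus $\E F_pF_q$ is a
correlation at distance $p+q$, and Cauchy--Schwarz gives $c_{p+q}^2\le c_{2p}c_{2q}$. Applied to spins at two
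fixed times, the same argument gives $G(u,s;v,t)\le g_{2p}$ at distance $2p$. So $(c_{2p})_p$ is log-convex
with growth rate at most $\lambda^2$. Hence $c_{2p}\le\lambda^{2p}c_0$, and
$c_{2p+1}\le(c_{2p}c_{2p+2})^{1/2}\le\lambda^{2p+1}c_0$.

Next take a finite tree that is symmetric about an edge. Let $\rho$ be the law of the path at an end of this
edge when the edge is removed. As in \cite{FSS76}, the function
\[
 x\mapsto\iint e^{-\frac J2\|\xi-\xi'-x\varphi\|_2^2}\,\rho(\mathrm d\xi)\rho(\mathrm d\xi')
\]
is maximal at $x=0$, because the Gaussian kernel is positive definite. Its second derivative at $0$ gives
$2(c_0-c_1)\le\|\varphi\|_2^2/J$. Together with $c_1\le\lambda c_0$ this yields
$c_r\le\|\varphi\|_2^2\lambda^r/(2J(1-\lambda))$. Divide by $\|\varphi\|_2^2$ and let the interval exhaust the
time axis. For the second claim, use $1+\sum_{r\ge1}\Delta d^{r-1}\lambda^r=(1+\lambda)/(1-d\lambda)$ and
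$\lambda\le1/2$.
\end{proof}

The next lemma shows that $d\lambda=1$ cannot hold on an interval. Its zero-temperature part uses
\eqref{eq:AG} with simultaneous derivatives in $J$ and $b$, as in \cite{Bj13}.

\begin{lemma}\label{lem:steep}
The bounds \eqref{eq:mf} hold, and $\lambda(\beta,tJ_c)\le t^\alpha/d$ for $0<t\le1$.
\end{lemma}

\begin{proof}
We have $\lambda\ge g_1\to1$ as $J\to\infty$, so $J_c<\infty$. Suppose that $\vartheta=J\tanh(\beta b)/b$ is less
than $1/\Delta$. On a finite tree, let $f(u)=\sup_s\av{\xi_u(s)\xi_o(0)}$. For $u\ne o$, inequality \eqref{eq:SL}
with $S$ the worldline of $u$ gives $f(u)\le\vartheta\sum_{v\sim u}f(v)$. The function $d^{-\mathrm{dist}(u,o)}$
satisfies the reverse inequality and dominates $f$ at $o$. As $\vartheta\Delta<1$, the maximum principle gives
$g_r\le d^{-r}$. This proves \eqref{eq:mf}.

Now consider \eqref{eq:mu} for the ferromagnet on a finite tree. Let $a,a'$ be time-zero sites above two vertices at
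distance $r$, and let $\pi$ be the path between these vertices.

\emph{Finite $\beta$.} Let $\mathcal A=\{a\leftrightarrow a'\}$, and let $n_e$ count the open copies of an edge $e$ of
the tree. With $p=1-e^{-2\tau J}$,
\[
 \partial_J\log G(a,a')=\frac{2\tau}{p}\sum_e\big(\E[n_e|\mathcal A]-\E n_e\big).
\]
All terms are nonnegative by FKG, and $2\tau/p\ge1/J$. For $e\in\pi$, the event $\mathcal A$ forces $n_e\ge1$. Applying FKG
to $(n_e-1)_+$ shows that the term of $e$ is at least $\Pp(n_e=0)\ge e^{-2\beta J}$. Thus
$J\partial_J\log G(a,a')\ge r\alpha$ for $J\le J_c$, and integration gives the claim.

\emph{Ground states.} Use the parameters $(e^sJ_c,e^{-2s}b)$ with $s\le0$, and denote $s$-derivatives by a dot. Spatial
couplings satisfy $\dot K=K\ge\tanh K$. Temporal couplings with transverse field $b'$ satisfy
$\dot K=2\tau b'/\sinh(2\tau b')\ge e^{-2\tau b'}=\tanh K$. Let $F$ be the set of all copies of edges of $\pi$, oriented
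away from $a$, and put
\[
 B=\max_x\sum_{(y,z)\in F}K_{yz}G(x,y)G(x,z).
\]
Multiply \eqref{eq:AG} by $K_{yz}$ and sum over $F$. The left side is at most $\dot G(a,a')$. By \eqref{eq:SL}, each of the
$r$ edges of $\pi$ contributes at least $G(a,a')$ to the first term on the right. Therefore
\[
 \dot G(a,a')\ge rG(a,a')-2B\dot G(a,a')-2BG(a,a').
\]
By Griffiths' inequality, $B$ is largest at $s=0$. At most two vertices of $\pi$ lie at a given distance from a given vertex.
In the limit $M\to\infty$, $\beta\to\infty$, Lemma~\ref{lem:tree} thus bounds $B$ by $2J_c\sum_j\chi_j\le(1-\lambda)^{-2}\le4$.
So $B\le5$ for large $\beta$ and $M$, and $\partial_s\log G(a,a')\ge(r-10)/11$ for $r\ge10$. The ground state depends only on
the ratio of coupling and transverse field, which is proportional to $e^{3s}$. Integration gives
$\lambda(\infty,tJ_c)\le t^{1/33}\lambda(\infty,J_c)$.
\end{proof}

\subsection{Proof of the Hessian bound}\label{sub:hessian}

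\begin{proof}[Proof of Theorem~\ref{thm:hessian}]
Repeated 2-lifts make the girth of $\cG$ arbitrarily large. We recall the known argument (cf.\ \cite{Cs16}). If the girth is
$g$, a uniformly random 2-lift has no shorter cycles, and on average it has as many $g$-cycles as $\cG$. Two disjoint copies
have twice as many, so some 2-lift has fewer. Now iterate.

A 2-lift of $\cG$ induces one of the graph underlying \eqref{eq:mu}. Fix a uniform field $h>0$, a vertex $u$ and $r\ge1$. By
Proposition~\ref{prop:lift}, we may bound $\av{S^z_u}_\beta$ in a lift in which the ball of radius $r$ around $u$ is a tree.
Freezing all spins outside this ball to $+1$ increases the magnetization. It adds a field $J$ for each of the at most
$\Delta d^r$ edges that leave the ball. Integrating the covariance bound of Proposition~\ref{prop:DSS} from zero field gives
\[
 \av{S^z_u}_\beta\le h\chi_{\rm tree}+J\Delta d^r\chi_r .
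\]
For $J<J_c$, the last term tends to zero as $r\to\infty$ by Lemmas~\ref{lem:tree} and~\ref{lem:steep}. Letting $h\downarrow0$
gives $\chi_\cG\le\chi_{\rm tree}$. For $J=tJ_c$ we have $1-d\lambda\ge1-t^\alpha\ge\alpha(1-t)$. If $t\ge1/2$, this yields
$\chi_\cG\le3/(\alpha(J_c-J))$. Monotonicity in $J$ then gives \eqref{eq:chi} for all $t$.

The graph on $V\times\mathbb Z_{2M}$ is a 2-lift of the graph on $V\times\mathbb Z_M$. Hence
$\chi_\cG(\beta,J)\le\chi_\cG(2\beta,J)$, and iteration gives $\chi_\cG(\beta,J)\le\chi_\cG(\infty,J)$.

Finally, let $\chi^M(J)=\tau\max_x\sum_y\av{\sigma_x\sigma_y}$ for the ferromagnetic case of \eqref{eq:mu}. Consider the measure
\eqref{eq:mu} of any $H\in\cH(J)$, with an arbitrary additional field on $V\times\mathbb Z_M$. Proposition~\ref{prop:DSS}, Griffiths'
inequality and the Schur test give
\begin{equation}\label{eq:cov}
 \|\operatorname{Cov}(\sigma)\|\le\chi^M(J)/\tau .
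\end{equation}
This implies $D^2_{\mathbf h}\log Z_M\le\beta\chi^M(J)$, and we let $M\to\infty$.
\end{proof}

\subsection{Gaussian linearization and entropy factorization}\label{sub:entropy}

We remove the spatial couplings by a gradual Gaussian linearization. This is the scheme of Bauerschmidt and Dagallier
\cite{BD24} and of Chen and Eldan \cite{CE22}, here with worldlines as spins. Its use at a critical point follows
\cite{BD24,CCYZ25}.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
The matrix $Q=\tau(J_{uv}+\Delta J\delta_{uv})\otimes1$ satisfies $0\le Q\le2\tau\Delta J$. Up to a constant, the spatial
interaction is $\frac12\av{\sigma,Q\sigma}$. Let $Y_t=tQ^{1/2}\sigma+W_t$, where $W$ is an independent Brownian motion. For
the priors $\mu$ and $\nu$, let $\mu_t$ and $\nu_t$ be the conditional laws of $\sigma$ given $Y_t$. Then
\[
 \mu_t(\sigma)\propto\mu(\sigma)\exp\big(\av{Q^{1/2}Y_t,\sigma}-\tfrac t2\av{\sigma,Q\sigma}\big).
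\]
This is \eqref{eq:mu} with couplings $(1-t)J_{uv}$ and a time-dependent field. By \eqref{eq:cov}, all its exponential tilts have
covariance at most $c_t=\chi^M((1-t)J)/\tau$. Its centred log-Laplace transform is therefore at most $c_t|\cdot|^2/2$. By the
entropy inequality,
\[
 |\E_{\nu_t}\sigma-\E_{\mu_t}\sigma|^2\le2c_t\KL(\nu_t\|\mu_t).
\]
Put $R(t)=\E\KL(\nu_t\|\mu_t)$, where $Y_t$ is generated from $\nu$. By the chain rule, $R(0)-R(t)$ is the relative entropy of
the two laws of $Y_t$. De Bruijn's identity then gives
\[
 -R'(t)=\tfrac12\E\big|Q^{1/2}(\E_{\nu_t}\sigma-\E_{\mu_t}\sigma)\big|^2\le2\Delta J\,\chi^M((1-t)J)\,R(t).
\]
Hence $\KL(\nu\|\mu)\le R(1)\exp\big(2\Delta\int_0^J\chi^M(s)\dd s\big)$.

The measure $\mu_1$ is a product over worldlines. So $\KL(\nu_1\|\mu_1)$ is at most the sum over $u$ of the averaged relative
entropies of $\sigma_u$ given $\sigma_{\ne u}$. The law of $Y_1$ given $\sigma$ is the same for both priors. By the chain rule,
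dropping the conditioning on $Y_1$ can thus only increase the average of each term. So $R(1)$ is at most the sum in \eqref{eq:AT}.

By Appendix~\ref{app}, $\chi^M(s)\le\chi_\cG(\beta,s)+1/(2\Delta J_c)$ for $s\le J_c$ and polynomially large $M$.
Theorem~\ref{thm:hessian} now bounds the exponential by $e\,(1-J/J_c)^{-12\Delta/\alpha}$. Since
$\chi_\cG(\beta,s)\le\chi_\cG(\infty,s)$, the zero-temperature constants may be used as well.
\end{proof}

\subsection{Proof of long-range order}\label{sub:LRO}

\begin{proof}[Proof of Theorem~\ref{thm:LRO}]
We find a finite tree on which clusters multiply, and then grow two clusters in a random graph until they meet.

\emph{Step 1: a supercritical tile.} Let $T_r$ be the rooted tree of depth $r$ in which each inner vertex has $d$ children. Let
$\rho_r$ be the equal-time correlation between its root and a leaf. Since $d\lambda>1$, some finite subtree has a correlation
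$g>d^{-r_0}$ at some distance $r_0$. This subtree lies within some distance $R$ of the path joining the two vertices. In $T_r$,
vertices of depth between $R$ and $r-R$ have the same $R$-neighbourhood as in the regular tree. Split a path from the root to a leaf
into segments of length $r_0$ in this range and at most $2R+r_0$ single edges. Griffiths' inequalities give $\rho_r\ge c'g^{r/r_0}$
with $c'>0$ independent of $r$. Thus $d^r\rho_r\to\infty$.

Consider the random-cluster measure for \eqref{eq:mu}, and the time window $I=[0,\min\{\beta,1\}/2]$. Call a vertex \emph{rigid} if all
its temporal edges in $I$ are open. Call an edge of the graph \emph{bridged} if one of its copies in $I$ is open. Under the product
measure with parameters $\tanh K_e$, both events have probability at least some $q>0$. This constant is uniform in large $M$ and, when we
approximate a ground state, in $\beta\ge1$. Fix $r$ with $q^3d^{r+1}\rho_r>2$. As $T_r$ is finite, this inequality persists in the
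discretized model for large $M$. In the ground-state case it persists for all large finite $\beta$.

A \emph{tile} is a copy of $T_r$ together with an edge entering its root. We \emph{sample} it by drawing the random-cluster measure of
$T_r$, and the above product measure on the copies of the entering edge. A leaf is \emph{reached} if the entering edge is bridged, the root
and the leaf are rigid, and their time-zero sites are connected inside $T_r$. By FKG, the expected number of reached leaves is at least
$2/d$.

\emph{Step 2: exploration.} Take $k$ terminals with one half-edge each, and a large even number $n$ of vertices with $\Delta$ half-edges
each. Pair the half-edges uniformly at random, erase loops and merge multiple edges. Fix terminals $u\ne v$ and put
$n_1=\lfloor n^{2/3}\rfloor$.

Sample the temporal edges of $u$ from the product measure. If $u$ is rigid, declare its half-edge active. In each step, take an active
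half-edge and reveal, one pairing at a time, the tile that it enters. If a pairing hits a terminal or a vertex seen before, end the step
and call it a \emph{collision}. Otherwise sample the tile and activate the $d$ free half-edges of each reached leaf. Perform $n_1$ steps,
or stop if no half-edge is active. Then do the same from $v$, whose half-edge is still unpaired with probability $1-o(1)$.

Each step is a collision with conditional probability $O(n^{-1/3})$. The number of active half-edges of the current exploration therefore
has increments in $[-2,d^{r+1}]$, with conditional mean at least $1/2$ for large $n$. With probability bounded below, any fixed number of
initial increments are positive. Afterwards Azuma's inequality and a union bound apply. So each exploration ends with at least $n_1/4$ active
half-edges with conditional probability at least some $\theta>0$, which does not depend on $k$, $n$, $M$ or the approximating $\beta$.

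With probability $1-o(1)$, collisions of the second exploration consume only $o(n_1)$ active half-edges of the first. Now pair the remaining
ones, one at a time. Since $n_1^2/n\to\infty$, with probability $1-o(1)$ one of them is paired with an active half-edge of the second
exploration. We sample this edge from the product measure. It is bridged with probability at least $q$, and then the sampled open edges connect
the time-zero sites of $u$ and $v$.

\emph{Step 3: comparison.} For a fixed pairing, the sampled edge sets are disjoint, and each is determined by the earlier samples. By the
conditional domination recalled above, the samples can be coupled successively so that they lie below the random-cluster configuration of the
whole graph. For large $n$, the average of $\av{S^z_uS^z_v}_\beta$ over the pairing is therefore at least $c=\theta^2q/2$. This bound survives
the limits in $M$ and $\beta$ at fixed $n$. Sum over $u,v$ and choose a pairing that is at least as good as the average.
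\end{proof}

\subsection{Proof of hardness at positive temperature}\label{sub:hardT}

As in \cite{SS14}, we reduce from MAX-CUT and use ordered graphs as classical spins. For a cubic graph $\mathcal K$ on $n$ vertices, let
\[
 \Opt=\max_{s\in\{\pm1\}^n}\Big(-\sum_{ij\in E(\mathcal K)}s_is_j\Big).
\]
There is $\gamma>0$ such that computing $\Opt$ up to $\gamma n$ is NP-hard \cite{AK00}. By multilinearity, the maximum of the same expression
over $[-m,m]^n$ is $m^2\Opt$. We may lower $J$ to a rational number above $J_c$. Constants that depend only on the gadget are built into the
reductions. We will also use that, for $\Sigma=\sum_{u\in U}S^z_u$ in a ferromagnet,
\begin{equation}\label{eq:fsum}
 \tfrac12[\Sigma,[H,\Sigma]]=2b\sum_{u\in U}S^x_u\le2b|U| .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}, part 2]
Take gadgets with $3k$ terminals. Let $\bar\xi$ be the average of the terminal paths and $y$ its time average. Expanding in eigenvectors of $H$
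and using $1-e^{-x}\le x$, we obtain $\E(\bar\xi(s)-\bar\xi(t))^2\le4b|s-t|/(3k)$ from \eqref{eq:fsum}. Hence $\E\|\bar\xi-y\|_2^2\to0$ as
$k\to\infty$. Along a subsequence, the law of $y$ converges to a symmetric law with second moment at least $c$. Let $m\ge\sqrt c$ be the maximum
of its support, and put $\delta=\gamma m^2/20$.

Call a gadget configuration \emph{bad} if $\bar\xi$ has $L^2$-distance more than $2\delta\sqrt\beta$ from every constant in $[-m,m]$. Along the
subsequence, the probability of this event tends to zero. The probability that $\bar\xi$ is within $2\delta\sqrt\beta$ of $m$, or of $-m$,
eventually exceeds some $p\in(0,1/2)$. Choose a rational $\kappa$ with $\delta\kappa\beta\ge\log(1/p)$. Then fix $k$ in the subsequence so large
that the bound by $p$ holds and
\[
 \Pp(\text{bad})\le e^{-3\kappa\beta},\qquad 24\kappa\beta/k\le\delta,\qquad \kappa/k\le J .
\]

Place a copy of the gadget at each vertex of $\mathcal K$. In each copy, order the terminals by an independent uniform permutation and cut the list
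into three groups of size $k$. Each edge of $\mathcal K$ uses one group at each end and matches their members in order, with coupling $-\kappa/k$.
The resulting Hamiltonian lies in $\cH(J)$. If $\pi$ denotes the permutations, then
\[
 \Phi_\pi:=\log Z-n\log Z_{\rm gadget}=\log\E e^{X_\pi},\qquad X_\pi=-\frac\kappa k\sum_{\text{new edges }uv}\int\xi_u\xi_v ,
\]
where $\E$ refers to independent gadgets. The average of $X_\pi$ over $\pi$ is $\bar X=-\kappa\sum_{ij}\int\bar\xi^i\bar\xi^j$. A transposition
changes $X_\pi$, and hence $\Phi_\pi$, by at most $4\kappa\beta/k$. Revealing the $3kn$ entries of $\pi$ one by one gives martingales with increments
of at most this size. Azuma's bound and Jensen's inequality yield
\begin{equation}\label{eq:azuma}
 0\le\E_\pi\Phi_\pi-\log\E e^{\bar X}\le24\kappa^2\beta^2n/k\le\delta\kappa\beta n,\qquad\Var_\pi\Phi_\pi=O(n).
\end{equation}

Replace $\bar\xi^i$ by zero in the bad copies and by a nearby constant in $[-m,m]$ in the others. This shows
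$\bar X\le\kappa\beta(m^2\Opt+6\delta n+3n_{\rm bad})$, where $n_{\rm bad}$ counts the bad copies. Moreover, $\E e^{3\kappa\beta n_{\rm bad}}\le2^n$.
For a lower bound, require each $\bar\xi^i$ to be within $2\delta\sqrt\beta$ of $ms_i$ for an optimal $s$. This has probability at least $p^n$.
Together,
\[
 \big|\log\E e^{\bar X}-\kappa\beta m^2\Opt\big|\le7\delta\kappa\beta n .
\]
By \eqref{eq:azuma}, $|\Phi_\pi-\kappa\beta m^2\Opt|\le9\delta\kappa\beta n$ with probability $1-o(1)$. An approximation of $\log Z$ up to
$\delta\kappa\beta n$ thus determines $\Opt$ up to $\gamma n/2$. The number of spins is a fixed multiple of $n$. An algorithm as in the theorem would
therefore give $\mathrm{NP}\subset\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\subsection{Proof of hardness at zero temperature}\label{sub:hard0}

The errors in \eqref{eq:azuma} grow with $\beta$, so ground states need a different reduction. Its first step is the construction of low-lying
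states from long-range order due to Horsch and von der Linden \cite{HL88}.

\begin{proof}[Proof of Theorem~\ref{thm:ground}, part 3]
Attach two new leaves, called \emph{twins}, to each terminal of a gadget. Let $H$ be the ferromagnet on this graph, shifted to have ground-state energy
zero. Let $\psi$ be its ground state and $P_\eta$ its spectral projection onto $[0,\eta]$. Let $\Sigma$ be the sum of $S^z$ over one twin from each pair.
Griffiths' inequalities and Theorem~\ref{thm:LRO} give $\|\Sigma\psi\|^2\ge4m_0^2k^2$, with $m_0>0$ independent of $k$. By \eqref{eq:fsum},
$\av{\Sigma\psi,H\Sigma\psi}\le2bk$. Since $\Sigma\psi\perp\psi$, the gap is $O(1/k)$. Moreover, for given $\eta>0$ and large $k$ we have
$\|P_\eta\Sigma\psi\|\ge m_0k$. So some twin $\ell$ satisfies
\begin{equation}\label{eq:slow}
 \|P_\eta S^z_\ell P_\eta\|\ge m_0 .
\end{equation}

Exchanging $\ell$ with its twin $\ell'$ commutes with $H$. On antisymmetric states, the twins form a singlet and drop out of $H$. Replacing the singlet by
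two spins polarized along the transverse field lowers the expected energy by $2b$. All antisymmetric states thus have energy at least $2b$, and
\begin{equation}\label{eq:twin}
 P_\eta S^z_\ell P_\eta=P_\eta S^z_{\ell'}P_\eta\qquad(\eta<2b).
\end{equation}

Fix a rational $\delta\le\min\{1/3,\gamma m_0^2/10\}$ with $\delta^2b\le J$. Put $\eta_j=b\delta^{4j}$ and $L=\lceil1/\delta\rceil$. Choose the gadget and
$\ell$ so that \eqref{eq:slow} holds for $\eta_L$. The norms $\|P_{\eta_j}S^z_\ell P_{\eta_j}\|$, $0\le j\le L$, are nonincreasing in $j$ and lie in $[m_0,1]$.
Two consecutive ones, $m\ge m'$ at the scales $\eta=\eta_j$ and $\eta'=\eta_{j+1}$, therefore differ by at most $\delta$.

Place a copy $H_i$ at each vertex $i$ of $\mathcal K$. For each edge of $\mathcal K$, join a twin in one copy to a twin in the other with coupling $-\eps$, where
$\eps=\delta^2\eta$. Use $\ell$ twice and $\ell'$ once in each copy, so that their degrees are at most three. Up to a known constant, the resulting Hamiltonian
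lies in $\cH(J)$. Let $E_0$ be its ground-state energy.

By spin-flip symmetry and \eqref{eq:twin}, a gadget has states of energy at most $\eta'=\delta^2\eps$ in which both twins have magnetization $m'$, or both $-m'$.
A product of such states gives
\[
 E_0\le n\delta^2\eps-\eps m'^2\Opt\le-\eps m^2\Opt+4\delta\eps n .
\]
For the lower bound, let $B=S^z\otimes S^z$ be the operator of a new edge between copies $i$ and $j$, and let $\Pi=P_{\eta,i}P_{\eta,j}$. For a unit vector $\phi$,
\[
 |\av{\phi,(B-\Pi B\Pi)\phi}|\le2\|(1-\Pi)\phi\|\le\delta+\frac{\av{\phi,(H_i+H_j)\phi}}{\delta\eta}.
\]
After multiplication by $\eps$ and summation over the edges, the last terms add up to $3\delta\sum_i\av{\phi,H_i\phi}$. They are absorbed by $\sum_iH_i\ge0$. By
\eqref{eq:twin}, $\Pi B\Pi=T_iT_j$ with $T=P_\eta S^z_\ell P_\eta$, whichever twins the edge uses. The operators $T_i$ commute and have norm $m$, so
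$\sum_{ij}T_iT_j\ge-m^2\Opt$. We conclude that
\[
 |E_0+\eps m^2\Opt|\le4\delta\eps n .
\]
An approximation of $E_0$ up to $\delta\eps n$ therefore determines $\Opt$ up to $\gamma n/2$. The number of spins is again a fixed multiple of $n$.
\end{proof}

\appendix
\section{Errors of the Trotter approximation}\label{app}

Write $H=H_z+H_x$ for the longitudinal and transverse parts. Let $Z_M=\Tr\mathsf T^M$ with $\mathsf T=e^{-\tau H_z/2}e^{-\tau H_x}e^{-\tau H_z/2}$. Evaluating the
trace in the $S^z$-basis gives \eqref{eq:mu}. If $\tau\Lambda\le1$, the positive matrices $\mathsf T$ and $e^{-\tau H}$ have spectra in $[e^{-1},e]$ and differ by
$O(\tau^2\Lambda^2)$ in norm. By Weyl's inequality, their ordered eigenvalues agree up to factors $e^{O(\tau^2\Lambda^2)}$. Hence
\begin{equation}\label{eq:trotter}
 |\log Z_M-\log Z|=O(\beta^2\Lambda^2/M).
\end{equation}

Now consider the ferromagnet with a coupling $s\le J_c$, a field $p$ at a vertex $u$, and a uniform field $q$. The numbers $\chi^M(s)$ and $\chi_\cG(\beta,s)$ are the
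maxima over $u$ of $\beta^{-1}\partial_p\partial_q$, applied at $p=q=0$ to $\log Z_M$ and to $\log Z$. All third derivatives of these functions are cumulants of
variables bounded by $\beta N$, and so they are $O(\beta^3N^3)$. For $|p|,|q|\le1$ we have $\Lambda=O(N)$. Comparing difference quotients of step $\eta\le1$ by means of
\eqref{eq:trotter} gives
\[
 |\chi^M(s)-\chi_\cG(\beta,s)|=O\Big(\eta\beta^2N^3+\frac{\beta N^2}{M\eta^2}\Big),
\]
uniformly in $s$. This is below any fixed constant if $1/\eta$ and then $M$ are chosen as suitable polynomials in $N$ and $\beta$.

\end{document}
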